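\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amssymb,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\ls}{\preccurlyeq}
\newcommand{\ov}{\overline}
\newcommand{\sumf}{\sideset{}{^\flat}\sum}

\title[Cubic $L$-functions with balanced conductors]{The second moment and nonvanishing of cubic Hecke $L$-functions with balanced conductors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A. de Faveri proved a sharp upper bound for the second moment of cubic Hecke $L$-functions over $\Q(\sqrt{-3})$ ordered by conductor. The difficult characters are $\chi_a\ov{\chi_b}$ with $N(a)$ and $N(b)$ of equal size. There the Lindel\"of hypothesis bounds the off-diagonal terms only by the size of the main term. We prove unconditionally an asymptotic formula with a power saving in this range, for $b$ in a set of positive density. We deduce that $L(\frac12,\chi)\ne0$ for a positive proportion of cubic characters ordered by the height of their Kummer radicand.
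\end{abstract}
\maketitle

\section{Introduction}

Let $K=\Q(\sqrt{-3})$, with ring of integers $\OO=\mathbb Z[\omega]$. For coprime squarefree $a,b\equiv1\pmod 9$, not both $1$, the product of residue symbols
\[
\chi_{a,b}=\Big(\frac{\cdot}{a}\Big)_3\,\ov{\Big(\frac{\cdot}{b}\Big)_3}
\]
is a primitive cubic Hecke character of conductor $ab$. It cuts out $K(\sqrt[3]{a/b})$. Our subject is the second moment
\[
\sum_b\sumf_a\Big|L\Big(\frac12,\chi_{a,b}\Big)\Big|^2\Phi\Big(\frac{N(a)}A\Big)
\]
in the balanced range $A\approx N(b)$. The flat means that $a\equiv1\pmod9$ is squarefree and prime to $b$. The weight $\Phi$ is smooth and compactly supported in $(0,\infty)$, with Mellin transform $\widehat\Phi$.

The base changes to $K$ of cubic Dirichlet characters have $b=\bar a$, and so are always balanced. S. Baier and M. P. Young \cite{BY} computed their first moment, and Z. Hong \cite{Hong} isolated a secondary term under GRH. Our family is the split form of that one: the two halves of the conductor vary independently.

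For $b=1$, C. David, A. de Faveri, A. Dunn, and J. Stucky \cite{DDFDS} evaluated the mollified second moment and obtained a positive proportion of nonvanishing. A. Diaconu, B. Ion, V. Pa\c{s}ol, and A. A. Popa \cite{DIPP}, building on \cite{Dia}, treated characters of any order. They also treated all cubic characters ordered by $N(ab^2)$, an ordering in which $b$ is typically bounded.

Ordering by the conductor $N(ab)$ is harder. A. de Faveri \cite[Theorem 1.2]{dF} proved the upper bound $X^{1+\eps}$ for the second moment, and \cite[Section 1.2]{DDFDS} points to the off-diagonal terms as the obstacle to a power saving. Indeed, if $N(a)\asymp N(b)\asymp H$, the approximate functional equation leads to
\[
\frac1H\sum_{N(a),N(b),N(m),N(n)\asymp H}\chi_{a,b}(m)\ov{\chi_{a,b}(n)}.
\]
Poisson summation leaves the length of each variable unchanged. Square-root cancellation in $a$ and $b$ gives only $H^2$, the size of the family. The same threshold occurs in the work of X. Li \cite{Li} and of Q. Shen and J. Stucky \cite{SS} on quadratic twists, where the savings are logarithmic. We pass this threshold by a power.

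To state the result, let $\varpi$ run over primes of $K$, write $x_\varpi=N(\varpi)^{-1/2-s}$, and put
\begin{gather*}
\mathfrak d_b=\frac{\pi}{36\sqrt3\,\zeta_K(2)}\prod_{\varpi\mid b}\frac{N(\varpi)}{N(\varpi)+1},\qquad
\mathcal G(s)=\Big(\frac{\sqrt3}{2\pi}\Big)^s\frac{\Gamma(\frac12+s)}{\Gamma(\frac12)(1-3^{-1/2-s})},\\
\mathcal D_b(s)=\prod_{\varpi\nmid3b}\frac1{N(\varpi)+1}\Big(1+\frac{N(\varpi)(1+x_\varpi^3)}{(1-x_\varpi^2)(1-x_\varpi^3)}\Big).
\end{gather*}
Thus $\mathcal D_b(s)/\zeta_K(1+2s)$ converges absolutely for $\Re s>-\frac16$. In all that follows,
\[
H^{\eta/2}\le P\le H^\eta,\qquad C=H/P,\qquad b=b_0pc.
\]
Here $p$ and $c$ run over primes $\equiv1\pmod9$ with norms in $(P,2P]$ and $(C,2C]$, and $b_0\equiv1\pmod9$ is squarefree. The coefficients $\alpha(p)$ and $\beta(c)$ are arbitrary and bounded by $1$.

\begin{theorem}\label{thm:moment}
There are absolute constants $\eta,\delta>0$ such that, for $N(b_0)\le H^\delta$ and $H^{1-\delta}\le A\le H^{1+\delta}$,
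\begin{multline*}
\sum_{p,c}\alpha(p)\beta(c)\sumf_a\Big|L\Big(\frac12,\chi_{a,b}\Big)\Big|^2\Phi\Big(\frac{N(a)}A\Big)\\
=2A\sum_{p,c}\alpha(p)\beta(c)\,\mathfrak d_b\Res_{s=0}\frac{(AN(b))^s\,\widehat\Phi(1+s)\mathcal G(s)^2\mathcal D_b(s)}s+O_\Phi(AH^{1-\delta}).
\end{multline*}
\end{theorem}

As $b_0$ and $P$ vary, the moduli $b$ fill a set of positive density. The power saving permits mollification, and this gives our second result.

\begin{theorem}\label{thm:nonvanishing}
For large $X$, there are $\gg X^2$ characters $\chi_{a,b}$ with $N(a),N(b)\le X$ and $L(\frac12,\chi_{a,b})\ne0$. Hence, if the elements $x\in K^\times$ are ordered by Weil height, the Dedekind zeta function of $K(\sqrt[3]x)$ is nonzero at $\frac12$ for a positive proportion of $x$.
\end{theorem}

Both theorems are unconditional. The factor $p$ is essential to the proof, so we do not obtain a power saving for the whole family ordered by conductor. The method also does not reach $b=\bar a$, and we prove nothing new about cubic Dirichlet characters.

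The argument starts, as in \cite{Dia,dF}, with Poisson summation in $a$. This produces products of Fourier coefficients of metaplectic Eisenstein series. We encode the dependence on $c$ in a vector-valued Eisenstein series $U_c$. The dependence on $p$ then becomes a sum of inner products between values of $U_c$ at Hecke neighbours. After Cauchy's inequality, their mean square is a Hecke operator acting on $U_c\otimes\ov{U_{c'}}$. This function is \emph{not} metaplectic, so its spectrum has Euler products. The Ramanujan bound would only recover the threshold. The gain comes from cancellation in the coefficients of adjoint $L$-functions.

The use of Cauchy's inequality and Hecke operators on a product of forms is modelled on A. Venkatesh \cite{Ven}. Factorable moduli are used in the spirit of \cite{BFI}, and a zero density estimate replaces GRH as in \cite{KM}.

Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:proof} reduces Theorem~\ref{thm:moment} to one estimate, which is proved in Section~\ref{sec:critical}. Section~\ref{sec:mollifier} proves Theorem~\ref{thm:nonvanishing}.

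\section{Preliminaries}\label{sec:prelim}

\subsection{Residue symbols}

Put $\lambda=\sqrt{-3}$, and call $m$ primary if $m\equiv1\pmod3$. For $m\ne0$, let $\chi_m$ be the cubic residue symbol modulo the part of $m$ prime to $3$. For primary $m,n$ we have $\chi_m(n)=\chi_n(m)$. The values $\chi_m(\omega),\chi_m(\lambda)$ depend only on $m$ modulo $9$, and equal $1$ if $m\equiv1\pmod 9$. Consequently,
\begin{equation}\label{eq:period}
\text{for $m$ primary and $r\neq0$, $\chi_m(r)$ depends only on $m$ modulo $\operatorname{lcm}(9,r)$.}
\end{equation}
Let $\Gamma(q)\subset\SL_2(\OO)$ be the principal congruence subgroup, and let $n(z)=\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$. By Kubota's theorem (see \cite{Pat}),
\[
\kappa\begin{pmatrix}r_1&r_2\\r_3&r_4\end{pmatrix}=\chi_{r_1}(r_2)
\]
is a character of $\Gamma(3)$. It equals $\ov{\chi_{r_1}}(r_3)$ if $r_3\ne0$. For a primitive vector $v=(m,u)$, put $\{v\}=\chi_m(u)$ if $\lambda\nmid m$, and $\{v\}=\chi_u(m)$ otherwise. The modulus $q$ is always a multiple of $27$.

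\begin{lemma}\label{lem:symbol}
\textup{(i)} If $m$ is primary and $\gamma\in\Gamma(q)$, then $\{v\gamma\}=\kappa(\gamma)\{v\}$.

\textup{(ii)} Fix $\sigma\in\SL_2(\OO)$ and a class of primitive $v$ modulo $q$. On this class, for $m\ne0$, we have $\{v\sigma^{-1}\}=\varphi(m)\chi_m(u)$ with $|\varphi(m)|=1$.
\end{lemma}

\begin{proof}
If $3\mid u$, then $v$ is the top row of an element of $\Gamma(3)$, and (i) is Kubota's theorem. In general, use $\{vn(x)\}=\{v\}$ and $\kappa(n(-x)\gamma n(x))=\kappa(\gamma)$ for $x\in\OO$. The second identity follows from \eqref{eq:period}.

By reciprocity and the supplementary laws, $\{v\sigma\}/\{v\}$ depends only on $v$ modulo $27$ when $\sigma=n(x)$ or $\sigma=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. These matrices generate $\SL_2(\OO)$. The same laws show that $\{v\}$ itself has the shape in (ii) on each class.
\end{proof}

For primary $m,n$ and $a\in\OO$, define
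\[
R(m,n;a)=\sum_{un-vm=a}\chi_m(u)\ov{\chi_n}(v),\qquad
\mathcal R(m,n;a)=\sum_{j\mid(m,n)}R\Big(\frac mj,\frac nj;a\Big).
\]
Here $(u,v)$ is taken modulo $\OO\cdot(m,n)$, and $j$ is primary.

\begin{lemma}\label{lem:kernel}
For primary $a$,
\begin{equation}\label{eq:kernel}
\mathcal R(m,n;a)=\sum_{\substack{t\in(\OO/a)^\times\\ m\equiv tn\ (a)}}\chi_a(t).
\end{equation}
In particular, this kernel in $m,n$ is positive semidefinite, and it equals $\chi_a(m)\ov{\chi_a}(n)$ for squarefree $a$.
\end{lemma}

\begin{proof}
The lattices $\Lambda_t=\{(m,n):m\equiv tn\ (a)\}$ are the sublattices of $\OO^2$ of determinant $a$ with both projections surjective. A primitive vector $(m,n)$ of $\Lambda_t$ extends to a basis by a vector $(u,v)$ with $un-vm=a$, unique modulo $(m,n)$. Every nonzero term of $R$ arises in this way, and $j$ accounts for the imprimitive vectors.

It remains to check that $\chi_m(u)\ov{\chi_n}(v)=\chi_a(t)$. If $(m,a)=1$, this follows from $un\equiv a\ (m)$, $-vm\equiv a\ (n)$ and reciprocity. Otherwise, add $9x(u,v)$ to $(m,n)$ so as to make $m$ prime to $a$. By \eqref{eq:period}, this changes neither side.
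\end{proof}

\subsection{Gauss sums}

Let $\psi(z)=\exp(2\pi i\operatorname{Tr}(z/\lambda))$, and give $\C/\OO$ measure $1$. Define $\widetilde\Phi(N(\xi))=\int_\C\Phi(N(z))\psi(-\xi z)\,dz$ and
\[
G_{u_0}(k,m)=\sum_{\substack{u\bmod qm\\u\equiv u_0\ (q)}}\chi_m(u)\psi\Big(\frac{ku}{qm}\Big).
\]
The usual evaluation at prime powers gives
\begin{equation}\label{eq:gauss}
|G_{u_0}(k,m)|^2\le N(m)N((k,m)).
\end{equation}
It also shows that $G_{u_0}(0,m)=0$ unless $m$ is a cube away from $q$.

\begin{lemma}\label{lem:poisson}
Let $f$ have period $q$, and let $p\nmid qmn$ be a primary prime. Put $\mathfrak c_p(k)=N(p)1_{p\mid k}-1$. Then
\begin{multline*}
\ov{\chi_p}(m)\chi_p(n)\sum_{(a,p)=1}f(a)R(m,n;a)\Phi\Big(\frac{N(a)}A\Big)\\
=\frac A{N(pq^2mn)}\sum_{u_0,v_0\bmod q}f(p(u_0n-v_0m))\sum_{k\in\OO}\mathfrak c_p(k)G_{u_0}(k,m)\ov{G_{v_0}(k,n)}\,\widetilde\Phi\Big(\frac{AN(k)}{N(pqmn)}\Big).
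\end{multline*}
The formula also holds for $p=1$, with $\mathfrak c_1(k)=1$.
\end{lemma}

\begin{proof}
Write the pair in the definition of $R$ as $(pu+hm,pv)$, with $h\in q\OO/pq\OO$. This absorbs $\ov{\chi_p}(m)\chi_p(n)$ and gives $a=pmn(u/m-v/n+h/p)$. The condition $p\nmid a$ becomes $h\ne0$. Now sum over $(u,v)$ modulo $q\OO\cdot(m,n)$, divide by $N(q)$, and apply Poisson summation to $v$ in classes modulo $qn$.
\end{proof}

Put $\Delta(R,M)=R+R^{1/3}M+(RM)^{2/3}$. The cubic large sieve \cite[Theorem 2]{HB} gives
\begin{equation}\label{eq:HB}
\sum_{0<N(r)\le R}\Big|\sum_{N(m)\le M}\mu^2(m)\alpha_m\chi_m(r)\Big|^2\ll(RM)^\eps\Delta(R,M)\sum|\alpha_m|^2,
\end{equation}
for $m$ primary. It is stated there for squarefree $r$, with $R+M+(RM)^{2/3}$ in place of $\Delta$. For general $r=r_1r_2^2r_3^3$, fix $r_3$ and the smaller of $r_1,r_2$.

\begin{lemma}\label{lem:sieve}
For any complex $\alpha_m$, with $d,k,m$ running over nonzero elements,
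\[
\sum_{N(d)\le D}\sum_{N(k)\le T}\Big|\sum_{N(m)\le M}\alpha_m\ov{\chi_m}(d)\frac{G_{u_0}(k,m)}{|m|}\Big|^2\ll N(q)^{O(1)}(DTM)^\eps\Delta(DT,M)\sum|\alpha_m|^2.
\]
\end{lemma}

\begin{proof}
Write $m=m_1m_2$, where $m_1$ is the primary product of the primes not dividing $q$ which divide $m$ exactly once. Fix $m_1$ modulo $q$. By the Chinese remainder theorem, $G_{u_0}(k,m)$ is $|m_1|\ov{\chi_{m_1}}(k)G_{u_1}(k,m_2)$ times a unimodular factor independent of $k$.

This vanishes unless every prime of $m_2$ divides $kq$. So Cauchy's inequality in $m_2$ costs only $(TMN(q))^\eps$. Use \eqref{eq:gauss}, put $e=(k,m_2)$, and apply \eqref{eq:HB} with $r=kd/e$. The claim follows since $N(e)\Delta(R/N(e),M/N(m_2))\le\Delta(R,M)$.
\end{proof}

\subsection{Estimating $L$-functions}

The next bound is de Faveri's \cite[Theorem 1.2]{dF}. We repeat his argument because we need uniformity in $t$.

\begin{lemma}\label{lem:upper}
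Let $\chi=\chi_x\ov{\chi_y}\ne1$, where $x\equiv y\pmod9$ are primary, coprime and squarefree. Then
\[
\sum_{N(xy)\le Q}|L(\tfrac12+it,\chi)|^2\ll Q^{1+\eps}(1+|t|)^{O(1)}.
\]
\end{lemma}

\begin{proof}
By symmetry take $N(x)\asymp X\ge Y\asymp N(y)$. We suppress $(XY)^\eps$ and powers of $1+|t|$. By the approximate functional equation, it suffices to show that
\[
\sum_{x,y}\Big|\sum_{N(m)\asymp M}\alpha_m\chi(m)\Big|^2\ll XYM
\]
for bounded $\alpha_m$ and $M^2\le XY$. By Lemma~\ref{lem:kernel} we may extend the sum smoothly to all primary $x$, using the kernel $\mathcal R$.

Fix $j$, put $M_j=M/N(j)$, and apply Lemma~\ref{lem:poisson} with $p=1$. The term $k=0$ is $\ll XYM_j^{2/3}$. By Lemma~\ref{lem:sieve} the other terms are $\ll X\Delta(R,M_j)$, where $R=M_j^2Y/X\le\min(Y^2,M_jY)$. This is $\ll XYM_j$. Now sum over $j$.
\end{proof}

We also use the zero density estimate of J. Thorner and A. Zaman \cite[Theorem 1.2]{TZ}. Let $\Pi$ run over the unitary cuspidal representations of $\mathrm{GL}_n$ over $K$ of analytic conductor at most $Q$, with central character trivial on the positive reals. Let $N_\Pi(\sigma,T)$ count the zeros of $L(s,\Pi)$ with $\Re s>\sigma$ and $|\Im s|\le T$. Then
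\begin{equation}\label{eq:density}
\sum_\Pi N_\Pi(\sigma,T)\ll_n(QT^2)^{10^7n^4(1-\sigma)}.
\end{equation}

\section{Proof of Theorem \ref{thm:moment}}\label{sec:proof}

\subsection{Initial treatment}

Let $Z\ge1$ be an auxiliary parameter. We write $F\ls G$ if $F\ll_\eps Z^{O_\eps(1)}H^\eps G$ for every $\eps>0$. A saving $F\ls H^{-\delta}G$ thus implies $F\ll Z^{O(1)}H^{-\delta/2}G$ with an absolute exponent. In proving such a bound we may assume that $Z$ is at most a small power of $H$. The absolute constant $\delta>0$ may decrease from line to line.

The weights $\Phi,V,W,W_i$ are supported in a fixed compact subset of $(0,\infty)$, and each of their derivatives is $\ls1$. Variables in smooth weights are separated by Mellin inversion without comment. In this section $m,n,\ell_i$ are primary.

Let $\X_b$ be a random completely multiplicative function on primary elements, vanishing at primes dividing $b$. At the other primes its values are independent. They equal $0$ with probability $1/(N(\varpi)+1)$, and are otherwise uniform among the cube roots of unity. Put
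\[
E_b(m,n)=\sumf_a\chi_{a,b}(m)\ov{\chi_{a,b}}(n)\Phi\Big(\frac{N(a)}A\Big)-\mathfrak d_bA\widehat\Phi(1)\,\E\big[\X_b(m)\ov{\X_b}(n)\big].
\]

\begin{proposition}\label{prop:box}
Suppose that $N(b_0\ell_1\ell_2)\le Z$, $H/Z\le A\le HZ$ and $M_1,M_2\le HZ$. Then
\[
\sum_{p,c}\alpha(p)\beta(c)\sum_{m,n}W_1\Big(\frac{N(m)}{M_1}\Big)W_2\Big(\frac{N(n)}{M_2}\Big)\frac{E_b(m\ell_1,n\ell_2)}{|mn|}\ls H^{2-\delta}.
\]
\end{proposition}

We shall deduce this from the following estimate, which is the heart of the paper. For a primary class $m_0$ modulo $q$, put
\begin{equation}\label{eq:Ac}
\mathcal A_c(k)=\frac1MV\Big(\frac{N(k)}{YN(c)}\Big)\sum_{m\equiv m_0\ (q)}\ov{\chi_c}(m)W\Big(\frac{N(m)}M\Big)G_{u_0}(k,m).
\end{equation}
Let $\mathcal A_c'(k)$ be a second sum of this kind, with the same $q$ and $Y$.

\begin{proposition}\label{prop:critical}
Suppose that $N(q)\le Z$, that $Y/P^2\in[1/Z,Z]$, and that both lengths $M$ lie in $[H/Z,HZ]$. Then
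\[
\sum_p\Big|\sum_c\beta(c)\sum_k\mathfrak c_p(k)\mathcal A_c(k)\ov{\mathcal A_c'(k)}\Big|\ls PH^{2-\delta}.
\]
\end{proposition}

\subsection{Removing the squarefree condition}

We begin the proof of Proposition~\ref{prop:box}. For $a\equiv1\pmod 9$ prime to $b_0p$, put
\[
\mathcal T(a,b)=\sum_{m,n}W_1\Big(\frac{N(m)}{M_1}\Big)W_2\Big(\frac{N(n)}{M_2}\Big)\frac{\mathcal R(m,n;a)\ov{\chi_b}(m)\chi_b(n)}{|mn|}.
\]
Let $S(A)$ be the sum of
\[
A^{-1}\alpha(p)\beta(c)\chi_{a,b}(\ell_1)\ov{\chi_{a,b}}(\ell_2)\,\mathcal T(a,b)\,\Phi(N(a)/A)
\]
over $p,c$ and squarefree $a$ prime to $b$. Let $S_D(A)$ be obtained by dropping the condition $c\nmid a$ and replacing $\mu^2(a)$ by $\sum_{d^2\mid a,\,N(d)\le D}\mu(d)$. We claim that, for $H/Z\le A\le H^{100}$,
\begin{equation}\label{eq:tail}
S(A)-S_D(A)\ls H/D+H/C.
\end{equation}

The sum \eqref{eq:kernel} vanishes unless $(m,a)=(n,a)=e$ and $\chi_a$ is induced by a character modulo $a/e$. It is then $O(N(e)^{1+\eps})$ times the value of that character at $m/n$, with a factor depending only on $a$ and $e$. Hence, for any fixed $J$,
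\[
\mathcal T(a,b)\ls\int|L(\tfrac12+it,\chi^*)|^2(1+|t|)^{-J}dt.
\]
Here $\chi^*$ is the primitive character inducing $\chi_a\ov{\chi_b}$. It is ramified at $p$.

Suppose first that $c\nmid a$. Write $a=a_1a_2^2a_3^3$ with $a_1a_2$ squarefree. Given $a_3$, each $\chi^*$ occurs $\ls1$ times, and its conductor has norm $\ls AH/N(a_2a_3^3)$. If $d^2\mid a$ with $N(d)>D$, then $N(a_2a_3^2)>D$. Lemma~\ref{lem:upper} therefore bounds these terms by $H/D$, up to $\ls$.

If $c\mid a$, fix $c$ as well. The conductor is then smaller by a factor $C^2$, and the total is $\ls H/C$. This proves \eqref{eq:tail}.

For $A'=H^{100}$, counting squarefree elements in residue classes shows that $S(A')$ equals the main term of Proposition~\ref{prop:box} divided by $A$, up to $O(1)$.

Next apply Lemma~\ref{lem:poisson} to $S_D$ for each $d$ and $j$, with $q=27b_0d^2\ell_1\ell_2$. The terms $k=0$ are independent of $A$, and the others are negligible for $A'$. So it suffices to bound the terms $k\ne0$ of $AS_D(A)$ by $(ZD)^{O(1)}H^{2-\delta}$. We then take $D$ to be a small power of $H$.

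\subsection{The off-diagonal terms}

Absorb $D$ into $Z$. The sum over $j$ has weight $1/N(j)$ and only shortens $M_1,M_2$, so we may take $j=1$. Fix $u_0,v_0$ and the classes of $m,n,p,c$ modulo $q$. Restrict to $N(k)\asymp YC$, and put $R=YC^2$. The decay of $\widetilde\Phi$ allows us to assume that $R\ls M_1M_2$.

We must bound $A/(P\sqrt{M_1M_2})$ times
\begin{equation}\label{eq:Sigma}
\sum_{p,c}\alpha(p)\beta(c)\sum_k\mathfrak c_p(k)\mathcal A_c^\flat(k)\ov{\mathcal A_c'^\flat(k)},
\end{equation}
where $\flat$ restricts the sum \eqref{eq:Ac} to $p\nmid m$.

For the part $-1$ of $\mathfrak c_p(k)$, fix $p$ and use Lemma~\ref{lem:sieve} with $d=c$. For the part with $k=pk'$, note that $G_{u_0}(pk',m)=\ov{\chi_m}(p)G_{pu_0}(k',m)$, and use the lemma with $d=pc$. The condition $p\nmid m$ is then automatic. Thus \eqref{eq:Sigma} is
\[
\ls P\big(\Delta(R,M_1)\Delta(R,M_2)\big)^{1/2}.
\]
If $M_1\ge M_2$, then $\Delta(R,M_1)\ls R^{1/3}M_1M_2^{1/3}$ and $\Delta(R,M_2)\ls R^{1/3}(M_1M_2)^{2/3}$. So the contribution is $\ls H^2(R/H^2)^{1/3}$. This suffices when $R\le H^{2-\delta_1}$, for a small constant $\delta_1>0$.

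If $R>H^{2-\delta_1}$, the hypotheses of Proposition~\ref{prop:critical} hold with $Z^{O(1)}H^{2\delta_1}$ in place of $Z$. It remains to remove $\flat$. Write $\mathcal A=\mathcal A^\flat+\mathcal A^\sharp$, fix $p$, and take norms over $(c,k)$. Lemma~\ref{lem:sieve} gives
\[
\|\mathcal A^\flat\|^2\ls H^2,\qquad\|\mathcal A^\sharp\|^2\ls H^2/P.
\]
When $p\mid k$, only the terms with $p^2\mid m$ survive in $\mathcal A^\sharp$. So on the set $p\mid k$,
\[
\|\mathcal A^\flat\|^2\ls\Delta(H^2/P^2,H)\ll H^2P^{-4/3},\qquad\|\mathcal A^\sharp\|^2\ls H^2/P^2.
\]
Removing $\flat$ therefore changes \eqref{eq:Sigma} by $\ls P^{1/2}H^2$. For $\delta_1$ small enough, Proposition~\ref{prop:box} follows from Proposition~\ref{prop:critical}.

\subsection{Sums of root numbers}

By reciprocity, the root number of $\chi=\chi_{a,b}$ is $\epsilon(\chi)=\epsilon_a\ov{\epsilon_b}$, where $\epsilon_a$ is the normalized Gauss sum of $\chi_a$. Also $\epsilon_{pc}=\epsilon_p\epsilon_c\ov{\chi_p}(c)$.

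\begin{lemma}\label{lem:root}
Let $N(b_0)\le Z$, $R\ls H^2$ and $\alpha'(a),\beta'(r)\ls1$. Then
\[
\sum_{p,c}\alpha(p)\beta(c)\sumf_{N(a)\ls H}\alpha'(a)\epsilon(\chi)\sum_{N(r)\asymp R}\frac{\beta'(r)\ov\chi(r)}{|r|}\ls H^2\Big(\Big(\frac R{H^2}\Big)^{1/6}+P^{-1/8}\Big).
\]
\end{lemma}

\begin{proof}
Detect $(a,pc)=1$ by M\"obius inversion, and use Cauchy's inequality in $r$ with \eqref{eq:HB}. This gives
\[
HR^{-1/2}\Delta(R,H)\ls H^2\big((R/H^2)^{1/6}+R^{-1/6}\big).
\]
If $R\le P^{3/4}$, fix $a$ and $r$ instead, and apply \eqref{eq:HB} to the bilinear form with kernel $\chi_p(c)$. This gives $H^2(R/P)^{1/2}$.
\end{proof}

\subsection{Completion of the proof}

The approximate functional equation reads
\[
|L(\tfrac12,\chi)|^2=2\sum_{m,n}\frac{\chi(m)\ov\chi(n)}{|mn|}\,\frac1{2\pi i}\int_{(1)}\mathcal G(s)^2\Big(\frac{N(ab)}{N(mn)}\Big)^s\frac{ds}s.
\]
Divide it smoothly into ranges $N(m)\asymp M_1$, $N(n)\asymp M_2$, with $M_1M_2\ls H^2$. Let $Z_1$ be a small power of $H$. If $M_1,M_2\le HZ_1$, apply Proposition~\ref{prop:box}.

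If, say, $M_1>HZ_1$, the functional equation turns the sum over $m$ into $\epsilon(\chi)$ times a sum of $\ov\chi$ of length $\ls H^2/M_1$. Lemma~\ref{lem:root} then applies with $R\ls H^2/Z_1^2$, and gives $H^2(Z_1^{-1/3}+P^{-1/8})$. The corresponding terms for $\X_b$ contribute $\ls H^2Z_1^{-1/3}$, because $m/n$ must be a cube.

Finally,
\[
\sum_{m,n}\E[\X_b(m)\ov{\X_b}(n)]N(mn)^{-1/2-s}=\mathcal D_b(s).
\]
Moving the contour to $\Re s=-\frac17$ gives the stated residue. Theorem~\ref{thm:moment} follows on taking $Z$ to be a sufficiently small power of $H$. \qed

\section{Cancellation in the critical range}\label{sec:critical}

We now prove Proposition~\ref{prop:critical}. We may fix $c$ modulo $q$. All exponents in factors $P^{O(1)}$ below are absolute, and $\eta$ is chosen small in terms of them.

\subsection{A vector-valued Eisenstein series}

Put $G=\SL_2(\C)$, $\Gamma=\Gamma(q)$ and $t_y=\operatorname{diag}(y^{1/2},y^{-1/2})$. For $g=n(z)t_yk_\infty$ with $k_\infty\in\mathrm{SU}(2)$, write $\Im g=y$. The height of $g$ is the maximum of $\Im(\sigma g)$ over $\sigma\in\SL_2(\OO)$. Integrals over $\C/q\OO$ are averages.

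Let $V_c$ be spanned by symbols $[v]$, for nonzero $v\in(\OO/c)^2$, subject to $[tv]=\chi_c(t)[v]$. The vectors $[1,j]$ and $[0,1]$ form an orthonormal basis. The group $\SL_2(\OO/c)$ acts unitarily by $\rho_c(\sigma)[v]=[v\sigma^{-1}]$. The vectors fixed by all $n(j)$ are spanned by
\[
e_0=N(c)^{-1/2}\sum_{j\bmod c}[1,j],\qquad e_\infty=[0,1].
\]
The diagonal torus acts on these two by $\ov{\chi_c}$ and $\chi_c$. In particular $V_c$ has no invariant vector.

Let $w$ be a Schwartz function on $\C^2$ with all seminorms $\ls1$. Summing over primitive vectors, put
\[
U_c(g)=\frac1C\sum_{v\equiv(m_0,cu_0)\ (q)}\{v\}\,w(vg/\sqrt C)\,[v].
\]
Derivatives of $U_c$ under right translation have the same form. By Lemma~\ref{lem:symbol}(i),
\begin{equation}\label{eq:auto}
U_c(\gamma g)=\ov\kappa(\gamma)\rho_c(\gamma)U_c(g)\qquad(\gamma\in\Gamma).
\end{equation}

Let $g=\sigma n(z)t_yk_\infty$, and absorb $k_\infty$ into $w$. By Lemma~\ref{lem:symbol}(ii),
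\begin{equation}\label{eq:expansion}
\rho_c(\sigma)^{-1}U_c(g)=\frac1C\sum_{m\neq0}\sum_u\varphi(m)\chi_m(u)\,w\Big(m\sqrt{\frac yC},\frac{u+mz}{\sqrt{yC}}\Big)[m,u]
\end{equation}
plus $O(1)$ terms with $m=0$. Here $(m,u)$ runs over a class modulo $q$, and the terms with $N(m)\ls C/y$ are the only ones that matter.

For $j\in q\OO$, substitute $u\mapsto jm+cu$ and use $\chi_m(c)\chi_c(m)=\ov{\chi_m}(c)$. The coordinate of $[1,j]$ in \eqref{eq:expansion} becomes $C^{-1}F_c((z+j)/c)$, where
\begin{equation}\label{eq:F}
F_c(z)=\sum_{m,u}\varphi(m)\ov{\chi_m}(c)\chi_m(u)\,w\Big(m\sqrt{\frac yC},\frac{c(u+mz)}{\sqrt{yC}}\Big).
\end{equation}
The coordinate of $e_\infty$ involves only multiples $m$ of $c$. For $y\ge C^{-1/2}$ we have $c\,\|\,m$, and the sum over $u$ carries the nontrivial character $\chi_c^2$. Poisson summation bounds that sum by $|m|$, up to $\ls$. Hence
\begin{equation}\label{eq:small}
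\langle U_c(g),\rho_c(\sigma)e_\infty\rangle\ls C^{-1/2}(1+y^{-3/2})\qquad(y\ge C^{-1/2}).
\end{equation}

\begin{lemma}\label{lem:pointwise}
If $g$ has height at most $2P^2$, then $\sum_c\|U_c(g)\|^2\ls C$, and $\|U_c(g)\|^2\ls C^{1/2}$ for each $c$.
\end{lemma}

\begin{proof}
Choose $\sigma$ so that $1\ll y\le2P^2\le C^{1/4}$. By Poisson summation, $F_c(z)=\sum_kf_c(k)\psi(kz/q)$, where
\[
f_c(k)=\frac{yC}{N(cq)}\sum_m\varphi(m)\ov{\chi_m}(c)\frac{G_{u_1}(k,m)}{N(m)}\,\widehat w\Big(m\sqrt{\frac yC},\frac{k\sqrt{yC}}{cqm}\Big).
\]
Here $\widehat w$ is the Fourier transform in the second variable. Only $N(k)\ls C/y^2$ matter. Orthogonality in $j$ and \eqref{eq:small} therefore give
\[
\|U_c(g)\|^2\ls C^{-1}+C^{-1}\sum_k|f_c(k)|^2.
\]
Only cubes away from $q$ contribute to $k=0$, so $|f_c(0)|^2\ls y^2(C/y)^{2/3}\le C$. For $k\ne0$, apply Lemma~\ref{lem:sieve} in dyadic ranges, with $\alpha_m\ls y/|m|$. Summed over $c$, this gives $y^2\Delta(C^2/y^2,C/y)\ll C^2$. For a single $c$ it gives $y^2\Delta(C/y^2,C/y)\ll C^{3/2}$.
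\end{proof}

From now on we multiply $U_c$ by a smooth $\SL_2(\OO)$-invariant cutoff, equal to $1$ up to height $P^2$ and to $0$ beyond $2P^2$. Lemma~\ref{lem:pointwise} then holds everywhere, also for derivatives. Points with $\Im g\asymp1/P$ have height $\ll P$ and are unaffected.

\subsection{Reduction to Hecke neighbours}

Let $V^\vee$ be the function on $\C$ with Fourier transform $V(N(\xi))$. Choose
\[
w(x_1,x_2)=W\Big(\frac{HN(x_1)}M\Big)V^\vee\Big(\frac{\sqrt Y\,x_2}{Pqx_1}\Big).
\]
With $\sigma=1$ and $y=1/P$, the function \eqref{eq:F} becomes
\[
F_c(z)=\frac M{YN(c)}\sum_k\mathcal A_c(k)\psi(kz/q).
\]
Define $U_c'$ and $F_c'$ from $\mathcal A_c'$ in the same way.

For an ideal $(l)$ prime to $q$ with $N(l)\ll P$, let $\mathcal H_l$ be the set of $\mathbf h\in l^{-1}M_2(\OO)$ with determinant $1$ and $\mathbf h\equiv1\pmod q$. Put
\[
\nu(\mathbf h,g)=\frac1C\sum_c\beta(c)\big\langle\rho_c(\mathbf h)^{-1}U_c(\mathbf hg),U_c'(g)\big\rangle.
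\]
By \eqref{eq:auto},
\begin{equation}\label{eq:nu}
\nu(\gamma'\mathbf h\gamma^{-1},\gamma g)=\ov\kappa(\gamma')\kappa(\gamma)\nu(\mathbf h,g)\qquad(\gamma,\gamma'\in\Gamma).
\end{equation}
Letting $h$ run over the nonzero classes of $q\OO/pq\OO$, define
\[
I_p=\sum_h\int_{\C/q\OO}\nu\big(n(h/p),n(z)t_{1/P}\big)\,dz,\qquad
Q_l=\int_{\Gamma\backslash G}\sum_{\mathbf h\in\Gamma\backslash\mathcal H_l}|\nu(\mathbf h,g)|^2dg.
\]

By Parseval's identity, the sum over $k$ in Proposition~\ref{prop:critical} is a multiple of
\[
\sum_h\int F_c(z+h/p)\ov{F_c'(z)}\,dz.
\]
Substitute $z\mapsto(z+j)/c$, average over $j$, and choose the representatives $h$ divisible by $c$. The integrand becomes $C^2/N(c)$ times the inner product in $\nu$, without its $e_\infty$ coordinate. That coordinate is controlled by \eqref{eq:small}.

After absorbing bounded factors into $\beta$, the left side of the proposition is thus
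\[
\ls H^2\sum_p|I_p|+H^2P^{O(1)}C^{-1}.
\]
It remains to prove
\begin{equation}\label{eq:goal}
\sum_p|I_p|\ls PH^{-\delta}.
\end{equation}

\begin{lemma}\label{lem:neighbours}
We have $|I_p|^2\ls P^{-1}\sum Q_p$, where the sum is over boundedly many choices of derivatives of $U_c$ and $U_c'$.
\end{lemma}

\begin{proof}
Replace $t_{1/P}$ by $t_{1/P}g$ in $I_p$, and apply Sobolev's inequality on a fixed ball in $G$. We are reduced to bounding
\[
J=\int_{\Gamma_\infty\backslash G}\phi(g)\sum_h\nu(n(h/p),g)\,dg,\qquad\Gamma_\infty=n(q\OO).
\]
Here $\phi\ll P^{-2}$ is independent of $h$ and is supported on $\Im g\asymp1/P$, a set of measure $\ls P^2$.

Fold the integral to $\Gamma\backslash G$ using \eqref{eq:nu}, and apply Cauchy's inequality in $(\mathbf h,g)$. Unfolding again gives
\[
|J|^2\le Q_p\int_{\Gamma_\infty\backslash G}\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}|\phi(g)\phi(\gamma g)|\,\Big|\sum_{h,h'}\kappa(\gamma')\ov\kappa(\gamma)\Big|\,dg.
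\]
The inner sum is over those $h,h'$ for which $\gamma'=n(h'/p)\gamma n(-h/p)$ lies in $\Gamma$.

Let $\gamma$ have entries $r_1,\dots,r_4$. Integrality of $\gamma'$ means that $r_3=pr$ and
\[
h'r_4\equiv h(r_1+h'r)\pmod p.
\]
So $h'$ determines $h$, which exists exactly when $p\nmid r_1+h'r$. The first column of $\gamma'$ is $(r_1+h'r,\,pr)$. By \eqref{eq:period} and reciprocity,
\[
\kappa(\gamma')\ov\kappa(\gamma)=\chi_p(r_1)\ov{\chi_p}(r_1+h'r).
\]
The sum over $h'$ is $-1$ if $p\nmid r$, and $N(p)-1$ otherwise.

If $\phi(g)\phi(\gamma g)\ne0$, then $N(r_3)\ll P^2$, and there are $O(1)$ values of $r_4$ for each $r_3$. Thus $O(P)$ cosets $\gamma$ have $p\mid r_3$, and $O(1)$ have $p^2\mid r_3$. The integral is $\ls P^{-4}\cdot P^2\cdot P$.
\end{proof}

\subsection{The spectral expansion}

Put $\Omega_{cc'}=U_c\otimes\ov{U_{c'}}$, and define $\Omega'_{cc'}$ likewise. The character $\kappa$ cancels in \eqref{eq:auto}. So the coordinates of $\Omega_{cc'}$ are ordinary automorphic functions of level $\mathfrak q=qcc'$. Opening the square gives
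\begin{equation}\label{eq:Hecke}
Q_l=\frac1{C^2}\sum_{c,c'}\beta(c)\ov{\beta(c')}\langle T_l\Omega_{cc'},\Omega_{cc'}'\rangle,\qquad
T_l\Omega(g)=\sum_{\mathbf h\in\Gamma\backslash\mathcal H_l}\rho(\mathbf h)^{-1}\Omega(\mathbf hg),
\end{equation}
where $\rho=\rho_c\otimes\ov{\rho_{c'}}$. The operator $T_l$ is the usual Hecke operator, of degree $\ls P^2$.

Let $\mathcal S$ denote an $L^2$ Sobolev norm of any fixed order on $\Gamma\backslash G$. Lemma~\ref{lem:pointwise} gives
\begin{equation}\label{eq:Sobolev}
C^{-2}\sum_{c,c'}\mathcal S(\Omega_{cc'})^2\ls1,\qquad C^{-2}\sum_c\|\Omega_{cc}\|^2\ls C^{-1/2}.
\end{equation}
For $c\ne c'$ the representation $\rho$ has no invariants. Hence $\Omega_{cc'}$ is the sum of a cuspidal part and an Eisenstein part. In Section~\ref{sec:Eis} we prove the following.

\begin{lemma}\label{lem:Eis}
We have $C^{-2}\sum_{c\ne c'}\|\Omega_{cc'}^{\rm Eis}\|^2\ls P^{O(1)}C^{-1/50}$.
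\end{lemma}

Each cuspidal constituent occurs in the restriction of a unitary cuspidal representation $\pi$ of $\mathrm{GL}_2$ \cite{LL}. On it $T_l$ acts by $N(l)\theta_\pi(l)$, where
\[
\sum_{(l,\mathfrak q)=1}\frac{\theta_\pi(l)}{N(l)^s}=\frac{L^{(\mathfrak q)}(s,\Ad\pi)}{\zeta_K^{(\mathfrak q)}(2s)}.
\]
By \cite{GJ}, $L(s,\Ad\pi)$ is a product of entire $L$-functions of cuspidal representations $\Pi$ of $\mathrm{GL}_n$ with $n\le3$.

By \eqref{eq:Sobolev}, the $\pi$ with archimedean parameter above $H^\eps$ contribute negligibly. For the others, each $\Pi$ has analytic conductor at most $H^{A_0}$, with $A_0$ absolute. If $\Pi$ is unramified at $c$ and $c'$, its analytic conductor is $\ls1$.

Call $\Pi$ exceptional if its analytic conductor is at most $H^{A_0}$ and $L(s,\Pi)$ has a zero with $\Re s>1-2\delta_0$ and $|\Im s|\le2H$. Choose the absolute constant $\delta_0>0$ small. By \eqref{eq:density}, only $O(C^{1/4})$ primes $c$ then divide the conductor of an exceptional $\Pi$. By Lemma~\ref{lem:pointwise}, these primes contribute $\ls PC^{-1/4}$ to $I_p$. We may therefore assume from the outset that $\beta$ vanishes on them.

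Now each $\Pi$ that occurs is either not exceptional or has analytic conductor $\ls1$. In both cases
\[
L(s,\Pi)\ls(1+|s|)^{O(1)}\qquad(\Re s=1-\delta_0).
\]
In the first case this follows from the Borel--Carath\'eodory and three circles theorems for $|\Im s|\le H$, and from convexity beyond. In the second it follows from convexity. Hence
\[
\sum_lW\Big(\frac{N(l)}P\Big)N(l)\theta_\pi(l)\ls P^{2-\delta_0}.
\]

Take $W\ge1_{[1,2]}$, and recall that $Q_l\ge0$. Combining \eqref{eq:Hecke}, \eqref{eq:Sobolev} and Lemma~\ref{lem:Eis}, we obtain
\[
\sum_pQ_p\le\sum_lW\Big(\frac{N(l)}P\Big)Q_l\ls P^{2-\delta_0}+P^{O(1)}C^{-1/100}.
\]
For small $\eta$ the first term dominates. Lemma~\ref{lem:neighbours} and Cauchy's inequality give $\sum_p|I_p|\ls P^{1-\delta_0/2}$, which is \eqref{eq:goal}.

\subsection{The Eisenstein spectrum}\label{sec:Eis}

It remains to prove Lemma~\ref{lem:Eis}. Write $\Omega=\Omega_{cc'}$ and $\mathbf e=\binom10$. For $\sigma\in\SL_2(\OO)$, the average of $\Omega(\sigma n(z)g)$ over $z\in\C/\mathfrak q\OO$ depends only on
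\[
x=g^{-1}\mathbf e\in\C^2,\qquad r=\sigma\mathbf e\in(\OO/\mathfrak q)^2.
\]
Call it $\Omega^N(x,r)$, and extend it by zero to imprimitive $r$. We use Lebesgue measure in $x$ and probability measure in $r$. If $g=t_yk_\infty$, then $|x|^2=1/y$ and $dx\asymp y^{-3}dy\,dk_\infty$.

By the Plancherel formula for Eisenstein series, $\|\Omega^N\|$ and $\|\Omega^{\rm Eis}\|$ agree up to factors $\ls1$. For $e,e'\in\{e_0,e_\infty\}$, put $f_{c,e}(z)=\langle U_c(\sigma n(z)g),\rho_c(\sigma)e\rangle$, a function on $\C/q\OO$. Averaging over translations modulo $c$ and $c'$ shows that
\[
\Omega^N=\sum_{e,e'}\Omega^{e,e'},\qquad\Omega^{e,e'}=\langle f_{c,e},f_{c',e'}\rangle\,\rho(\sigma)(e\otimes\ov{e'}).
\]
Under multiplication of $r$ by $(\OO/cc')^\times$, the four components transform by the four characters $\chi_c^{\pm1}\chi_{c'}^{\pm1}$.

\medskip\noindent\emph{Truncation.}
Put $X_{e,e'}^2=C^{49/50}$ if $e=e'=e_\infty$, and $X_{e,e'}^2=C^{26/25}$ otherwise. We claim that
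\begin{equation}\label{eq:truncate}
\|\Omega^N\|\ls\sum_{e,e'}\big\|\Omega^{e,e'}1_{|x|\le2X_{e,e'}}\big\|+C^{-1/100}\mathcal S(\Omega).
\end{equation}
To see this, define
\[
\Theta(x,r)=\sum_{l\ne0}N(l)^{-2}\sum_{lr'\equiv r}\Omega^N(x/l,r').
\]
By unfolding, the pairing of $\Theta$ with a test function $f$ is a constant times the pairing of $\Omega$ with $\sum_{\xi\in\OO^2\setminus0}f(g^{-1}\xi,\xi)$. Since $\Omega$ has mean zero, Poisson summation in $\xi$ gives $\widehat\Theta=\Theta$. Here the hat is the unitary Fourier transform with kernel $\psi((\det(x',x)-\det(r',r))/\mathfrak q)$. It interchanges the components with inverse characters.

The terms with $c\mid l$ or $c'\mid l$ vanish, since $V_c$ has no invariants. Any other term has norm $\ls\|\Omega^N\|/N(l)$. Decompose under the characters of $\C^\times\times(\OO/\mathfrak q)^\times$. The sum over $l$ prime to $\mathfrak q$ then acts by $6L^{(\mathfrak q)}(1,\Xi)$, where $\Xi$ is a unitary Hecke character with cubic ramification at $c$. This value and its reciprocal are at most $\ll$ a small power of $N(\mathfrak q)$ times the analytic conductor. Large archimedean parameters are controlled by derivatives. Hence
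\[
\|\Theta\|\ls\mathcal S(\Omega),\qquad\|\Omega^N\|\ls\|\Theta\|+H^{-1}\mathcal S(\Omega).
\]

Let $\Theta_1=\widehat{\Theta}_2$ be two paired components, with cutoffs $X_1,X_2$. Split $\Theta_2$ smoothly at $|x|\asymp X_2$, and call the outer part $\Theta_2''$. The Lie derivatives control $|x|\nabla$, so
\[
\big\|\widehat{\Theta_2''}1_{|x|>X_1}\big\|\ll\frac{|\mathfrak q|}{X_1}\|\nabla\Theta_2''\|\ls\frac{|\mathfrak q|}{X_1X_2}\mathcal S(\Omega)\ls C^{-1/100}\mathcal S(\Omega).
\]
What remains is the norm of $\Theta_i$ on $|x|\le2X_i$. There only $N(l)\le H^{O(1)}$ occur, because of the height cutoff. The triangle inequality in $l$ now proves \eqref{eq:truncate}.

In view of \eqref{eq:Sobolev}, it suffices to show that
\begin{equation}\label{eq:mass}
\frac1{y^2C^2}\sum_{c,c'}|\langle f_{c,e},f_{c',e'}\rangle|^2\ls P^{O(1)}C^{-1/25}\qquad\big((2X_{e,e'})^{-2}\le y\le2P^2\big).
\end{equation}
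Put $t=Cy^2$. We bound the trace and the norm of the Gram matrix of the $f_{c,e}$.

\medskip\noindent\emph{The trace.}
We have
\begin{equation}\label{eq:trace}
\sum_c\|f_{c,e}\|^2\ls P^{O(1)}(1+t).
\end{equation}
Indeed, on the support write $\sigma n(z)g=\gamma g'$, with $\gamma\in\Gamma$ and $\|g'\|\ls P$. Put $\xi=\gamma^{-1}\sigma\mathbf e=g'x$. This is a primitive vector with $|\xi|^2\ls P^2/y$. Each $\xi$ occurs for a set of $z$ of measure $\ls P^{O(1)}y^2$. Each point of $\mathbb P^1(\OO/c)$ is represented by $\ls P^{O(1)}(1+1/t)$ such $\xi$.

Up to a unimodular scalar, $\rho_c(\gamma^{-1}\sigma)e$ depends only on that point. Distinct points give orthogonal vectors. This is clear for $e_\infty$, and for $e_0$ it follows from $\sum_{v\in\mathbb P^1}\chi_c(v\xi')\ov{\chi_c}(v\xi)=0$. Sobolev's inequality in $g'$ and Bessel's inequality therefore give
\[
\|f_{c,e}\|^2\ls P^{O(1)}(y^2+1/C)\,\mathcal S(U_c)^2.
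\]
Now \eqref{eq:trace} follows from Lemma~\ref{lem:pointwise}.

\medskip\noindent\emph{The norm.}
For $\sum|\beta_c|^2\le1$ we have
\begin{equation}\label{eq:norm}
\Big\|\sum_c\beta_cf_{c,e_0}\Big\|^2\ls P^{O(1)}C^{2/75}(t^{1/3}+t^{2/3}).
\end{equation}
The height cutoff is common to all $c$, so it may be dropped. Put
\[
\beta^*(m)=\sum_c\beta_c(C/N(c))^{1/2}\chi_c(m).
\]
By \eqref{eq:expansion}, the $k$-th Fourier coefficient of the sum in \eqref{eq:norm} is
\[
\frac y{C^{1/2}N(q)}\sum_m\varphi(m)\beta^*(m)\frac{G_{u_1}(k,m)}{N(m)}\,\widehat w\Big(m\sqrt{\frac yC},\frac{k\sqrt{yC}}{qm}\Big).
\]
For $k=0$, the trivial bound $\beta^*(m)\ll C^{1/2}$ shows that its square is $\ls t^{2/3}$.

For $k\ne0$, use Lemma~\ref{lem:sieve} with $d=1$, and \eqref{eq:HB} for $\sum|\beta^*(m)|^2$. The range $N(m)\asymp M'\ls C/y$ contributes
\[
\ls\frac{y^2}{CM'}\Delta\Big(\frac{M'}{yC},M'\Big)\Delta(M',C)\ls\frac{y^3}{C^2}\Delta\Big(\frac1{y^2},\frac Cy\Big)\Delta\Big(\frac Cy,C\Big).
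\]
For $1/C\le y\le1$ this is $\ll C^{-2}y^3\cdot Cy^{-5/3}\cdot C^{4/3}y^{-2/3}=t^{1/3}$. Extending the range of $y$ costs at most $P^{O(1)}C^{2/75}$. This proves \eqref{eq:norm}.

\medskip\noindent\emph{Conclusion.}
Suppose that $e$ or $e'$ is $e_0$. The sum in \eqref{eq:mass} is at most the product of the bounds \eqref{eq:trace} and \eqref{eq:norm}. Since $C^{-27/25}\ll t\ll CP^4$, the left side of \eqref{eq:mass} is
\[
\ls P^{O(1)}C^{-73/75}(t^{-2/3}+t^{2/3})\ll P^{O(1)}C^{-1/4}.
\]
Suppose that $e=e'=e_\infty$. For $y\le C^{-1/10}$, two applications of \eqref{eq:trace} give
\[
P^{O(1)}(y^{-2}C^{-2}+y^2)\ll P^{O(1)}C^{-1/25}.
\]
For $y>C^{-1/10}$, use \eqref{eq:small}. This proves Lemma~\ref{lem:Eis}, and with it Proposition~\ref{prop:critical}. \qed

\section{Evaluation of the mollified moments and nonvanishing}\label{sec:mollifier}

We prove Theorem~\ref{thm:nonvanishing} by comparing two mollified moments, as in \cite{Sou,DDFDS}. Let $\theta>0$ be a small constant. Take
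\[
N(b_0)\le X^\theta,\qquad H=\frac X{4N(b_0)},\qquad A=\frac X2,\qquad B=H^\theta,\qquad Z=H^{5\theta},
\]
and let $X^{2\eta/3}\le P\le X^{3\eta/4}$. Let $\Phi\ge0$ be nonzero and supported in $[1,2]$. Write $\langle\,\cdot\,\rangle$ for the sum over $p,c,a$ with weight $\Phi(N(a)/A)$, divided by
\[
\mathcal N=A\widehat\Phi(1)\sum_{p,c}\mathfrak d_b\asymp\frac{\mathfrak d_{b_0}X^2}{N(b_0)\log^2X}.
\]

Fix an even smooth probability density $\varrho$ on $[-1,1]$, and put $\check\varrho(s)=\int\varrho(u)B^{us}du$. The functional equation gives $L(\frac12,\chi)=\mathcal L+\epsilon(\chi)\ov{\mathcal L}$, where
\[
\mathcal L=\sum_m\frac{\chi(m)}{|m|}\frac1{2\pi i}\int_{(1)}\mathcal G(s)\check\varrho(s)\Big(\frac{|ab|}{N(m)}\Big)^s\frac{ds}s.
\]
Our mollifier is
\[
\mathcal M=\sum_\ell\frac{\mu(\ell)\chi(\ell)}{|\ell|}\frac1{2\pi i}\int_{(1)}\check\varrho(z)N(\ell)^{-z}\frac{dz}z.
\]
It is supported on $N(\ell)\le B$, and $\mathcal L$ has effective length at most $HZ$.

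For small $\theta$, Lemma~\ref{lem:root} gives $\langle\epsilon(\chi)\ov{\mathcal L}\mathcal M\rangle=o(1)$. Proposition~\ref{prop:box} allows us to replace $\chi$ by $\X_b$ in $\langle\mathcal{LM}\rangle$ and $\langle|\mathcal{LM}|^2\rangle$, with error $o(1)$.

In $\E[\mathcal{LM}]$ only the terms with $m\ell$ a cube survive, so the series converges absolutely and uniformly. For fixed $m$ and $\ell$, the two weights tend to $\mathcal G(0)$ and $\frac12$. Since $\sum_{\ell\mid r}\mu(\ell)=0$ for $r\ne1$, we obtain
\[
\langle L(\tfrac12,\chi)\mathcal M\rangle=\tfrac12\mathcal G(0)+o(1).
\]

We estimate $\E|\mathcal{LM}|^2$ by the Fourier method familiar from \cite{GT}. It is a fourfold integral in $s_1,s_2,z_1,z_2$, which we take on the lines with real part $1/\log B$. The expectation in the integrand is
\[
\prod_{\varpi\nmid3b}\Big(1+\frac{(N(\varpi)^{-s_1}-N(\varpi)^{-z_1})(N(\varpi)^{-s_2}-N(\varpi)^{-z_2})}{N(\varpi)}+O(N(\varpi)^{-3/2})\Big).
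\]
On these lines,
\[
\sum_\varpi\frac{|N(\varpi)^{-s}-N(\varpi)^{-z}|^2}{N(\varpi)}\ll\log(2+|s-z|\log B).
\]
So the product grows at most polynomially in $|s_i|\log B$ and $|z_i|\log B$, uniformly in $b$. The factors $\check\varrho$ decay rapidly in the same variables, and $|ab|^{s_i}\mathcal G(s_i)\ll_\theta1$. Hence
\[
\langle|L(\tfrac12,\chi)\mathcal M|^2\rangle\le4\langle|\mathcal{LM}|^2\rangle\ll1.
\]

By Cauchy's inequality, $L(\frac12,\chi_{a,b})\ne0$ for $\gg\mathcal N$ triples $(a,p,c)$. All of them satisfy $N(a),N(b)\le X$. Since $N(b_0)<N(p)<N(c)$, the element $b$ determines $b_0$, $p$ and $c$. Summing over $b_0$ and over dyadic values of $P$ gains a factor $\gg\log X$ each time. This gives $\gg X^2$ distinct characters.

Finally, $a/b$ has relative Weil height $\max(N(a),N(b))$, and $K^\times$ has $O(X^2)$ elements of height at most $X$. The zeta function of $K(\sqrt[3]{a/b})$ takes the value $\zeta_K(\frac12)|L(\frac12,\chi_{a,b})|^2$ at $\frac12$, and $\zeta_K(\frac12)\ne0$. This completes the proof of Theorem~\ref{thm:nonvanishing}. \qed

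\end{document}
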